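\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{prob}{Problem}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\bq}{\mathbf q}
\newcommand{\bn}{\mathbf n}
\newcommand{\bz}{\mathbf z}
\newcommand{\bF}{\mathbf F}
\newcommand{\bN}{\mathbf N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\se}{\mathsf e}
\newcommand{\sn}{\mathsf n}
\newcommand{\sh}{\mathsf h}
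\newcommand{\sC}{\mathsf c}
\newcommand{\sS}{\mathsf s}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\qt}{q_{\rm t}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\di}{div}

\begin{document}

\title{Unsteady Transonic Regular Shock Reflection in Potential Flow:\\ Curved Wedges and Global-in-Time Stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study regular shock reflection for two-dimensional potential flow without assuming self-similarity, in the range between the sonic and the detachment angles. First, we solve for short time the problem of a plane shock hitting an arbitrary smooth symmetric curved wedge, whenever the tangent wedge has a Chen--Feldman solution that is strictly subsonic at the reflection point. Second, we prove that all weak transonic reflections with a straight reflected shock, and their self-similar neighbors, are nonlinearly asymptotically stable: perturbed solutions exist for all time, form no new shocks, and converge at the rate $t^{-1/2}$. The main ingredient is the non-obliqueness of the weak shock condition at the reflection point. It allows the path of this point to be prescribed, and it makes the boundary vector field of the shock an outgoing Morawetz multiplier.
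\end{abstract}

\section{Introduction}

This paper deals with the regular reflection of a shock when the flow is not self-similar. The question goes back to von Neumann \cite{vN} in 1943 and to the two classical criteria for the end of regular reflection, the sonic criterion and the detachment criterion. Between the two, the flow behind the reflected shock is subsonic relative to the reflection point. Sound waves then reach that point, and one has to decide whether the reflection survives them.

For self-similar potential flow much is known. Chen--Feldman \cite{CF1,CF2} constructed the regular reflection of a plane shock by a straight wedge, up to the detachment angle or a critical angle. Chen--Feldman--Xiang \cite{CFX1,CFX2} obtained the convexity of the shock, uniqueness, and continuous dependence on the wedge angle. Elling \cite{E1} gave counterexamples to the sonic criterion by showing that weak transonic reflections with a straight reflected shock persist when the parameters are changed; see also \cite{E2}. In these results both the solutions and their perturbations are self-similar.

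Less is known for time-dependent perturbations. There is a local theory for a single shock \cite{MT}, for reflection by a smooth wall \cite{Ch}, and for a nearly normal shock meeting a wall \cite{FXX,FHXX}. Linearized problems in an angle were studied in \cite{Bl,BT,Es,Te}. To our knowledge, two basic problems have remained open: the reflection--diffraction of a plane shock by a wedge with curved sides, and the nonlinear dynamic stability of a regular reflection.

We solve the first problem, for short time, in the whole strictly subsonic range of the Chen--Feldman theory (Theorem \ref{thm1}). We solve the second, globally in time, for Elling's reflections (Theorem \ref{thm2}). Thus the sonic criterion fails in the dynamic sense as well. Neither result restricts the strength of the shocks. We do not prove the long-time stability of the Chen--Feldman solutions themselves.

Our starting point is an idea of Chen--Chen--Xiang \cite{CCX} for steady flow past three-dimensional wedges. For a weak transonic shock, the boundary conditions are not oblique at the edge. An additional Dirichlet condition can therefore be assigned there, which keeps the shock attached, and the solution is $C^{1,\alpha}$. (In the self-similar problem, the effect of the weak type on the corner exponent was found in \cite{E1}.) We take as the edge the world line of the reflection point. The equation is now hyperbolic, so the barriers of \cite{CCX} are not available. Instead, we observe that non-obliqueness makes the tangential part of the shock condition point away from the edge, as a Morawetz multiplier \cite{Mo} does. In two dimensions this multiplier produces a term of the wrong sign. The edge condition and the weak type together absorb that term. The resulting estimate controls both the free boundary and the non-Lipschitz coefficients at the edge. For a straight shock, the multiplier can be joined to the scaling field along a circle of the hyperbolic plane, and this gives decay.

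Some other tools are borrowed. The use of a formal expansion followed by an estimate with a large power of $t$ as weight follows Alinhac \cite{Al}. Weighted multipliers for global shocks in expanding regions appear in \cite{Go,CXY}. In Lemma \ref{lem-ell}, the power test function is modeled on \cite{CF3}, and the use of convexity on \cite{CFX2}. For the related ramp problem, see \cite{EL,BCF}.

In \S2 we formulate the free boundary problem and state the main theorems. In \S3 we fix the domain and state the linear result, Theorem \ref{thm-lin}, which is proved in \S4. The main theorems are proved in \S5.

\section{Mathematical Formulation and Main Theorems}

\subsection{The Equation for Unsteady Potential Flow}

Let $\gamma>1$ and $\bz=(t,x)\in\R^{1+2}$. For $p=(p_0,p')\in\R^{1+2}$, set
\[
\rho(p)=\Big((\gamma-1)\big(B-p_0-\tfrac12|p'|^2\big)\Big)^{\frac1{\gamma-1}},\qquad c^2=\rho^{\gamma-1},\qquad J(p)=(\rho,\rho p')=-\nabla_p\big(\rho^\gamma/\gamma\big),
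\]
where $B$ is the Bernoulli constant. The potential $\Phi$, with $\p\Phi=(\Phi_t,\nabla\Phi)$, satisfies
\begin{equation}\label{pf}
\di_{\bz}J(\p\Phi)=0,
\end{equation}
and $\nabla\Phi$ is tangent to solid walls. Ahead of the reflected shock is a uniform state (1), with potential $\Phi_1=p_1\cdot\bz$, density $\rho_1$, and velocity $(-u_1,0)$. On the reflected shock, with space-time normal $\boldsymbol\nu$, the Rankine--Hugoniot and entropy conditions are
\begin{equation}\label{RH}
\Phi=\Phi_1,\qquad \big(J(\p\Phi)-J(p_1)\big)\cdot\boldsymbol\nu=0,\qquad \rho>\rho_1 .
\end{equation}

\subsection{Self-Similar Reflections}

Let the gas fill the sector $\{|\arg x|<\Theta\}$ with vertex $O$, where $\Theta\in(0,\pi)$ and $\Theta\neq\frac\pi2$. Write a self-similar potential as $\bar\Phi=t(\varphi(\xi)+\frac12|\xi|^2)$ with $\xi=x/t$. Let $\bq=\nabla\varphi$ be the pseudo-velocity. State (1) has $\varphi_1$ and $\bq_1$.

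\begin{defn}[Background Solutions]\label{def-bg}
A background solution is an even function $\varphi$ of $\xi_2$ on a bounded symmetric Lipschitz subdomain $\Omega$ of the sector, with the following properties.
\begin{enumerate}
\item $\p\Omega$ consists of two segments $OP^\pm$ on the walls and a curve $\Gamma$ joining $P^+$ and $P^-$. Both $\varphi$ and $\Gamma$ are $C^{1,\alpha_0}$ up to the corners $O,P^\pm$ for some $\alpha_0\in(0,1)$, and $C^\infty$ elsewhere.
\item $\bar\Phi$ satisfies \eqref{pf}, the slip condition, and \eqref{RH}. With $\bn$ the outer normal on $\Gamma$, the speeds $q^-=-\bq_1\cdot\bn$ and $q^+=-\bq\cdot\bn$ satisfy $q^->q^+>0$ on $\overline\Gamma$.
\item $|\bq|<c$ on $\overline\Omega$, and $\Gamma$ has curvature $\kappa\ge0$ with respect to $\Omega$.
\item Let $\omega_0$ be the angle of $\Omega$ at $P^\pm$, and let $\rho_2,c_2,M_2$ be the values of $\rho,c,|\bq|/c$ there. Then $\omega_0<\frac\pi2$, and the shock is of weak type:
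\begin{equation}\label{weak}
(1-M_2^2)\tan^2\omega_0<\rho_1/\rho_2 .
\end{equation}
\end{enumerate}
\end{defn}

The shock polar at $P^\pm$ is $(\rho\bq-\rho_1\bq_1)\cdot(\bq-\bq_1)=0$. The derivative of its left side in $\bq$, in the direction of the flow along the wall, is
\begin{equation}\label{mu1}
(q^--q^+)\cos\omega_0\cot\omega_0\,\big(\rho_1-\rho_2(1-M_2^2)\tan^2\omega_0\big).
\end{equation}
This is the number $\mu_1$ of \cite[Proposition 5.2]{CCX}, which is positive for weak transonic shocks. So \eqref{weak} is the usual notion of weak type. We consider two families of backgrounds.

\emph{The Chen--Feldman solutions.} A plane shock $x_1=-\upsilon t$ between state (1) and a state (0) at rest hits a straight wedge of half-angle $\theta_{\rm w}=\pi-\Theta$. By \cite{CF2}, a regular reflection with the weak state (2) exists for all $\theta_{\rm w}\in(\theta_{\rm w}^{\rm c},\frac\pi2)$. Here $\theta_{\rm w}^{\rm c}$ is a critical angle, equal to the detachment angle if $u_1$ does not exceed the sound speed of state (1). We call such a $\theta_{\rm w}$ \emph{subsonic} if $M_2<1$, as is the case near the detachment angle. For subsonic $\theta_{\rm w}$ the solution satisfies Definition \ref{def-bg}. The convexity is proved in \cite{CFX1}, and the other properties in \cite{CF2}; see the summary in \cite[\S\S3--4]{CFX2}.

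\emph{Flat reflections} (called trivial in \cite{E1}). Here $\Theta<\frac\pi2$, the gas in $\Omega$ is uniform and at rest, and $\Omega$ is the triangle cut off by the shock $\xi_1=q^+$. Then $\omega_0=\frac\pi2-\Theta$, and Definition \ref{def-bg} reduces to
\begin{equation}\label{flat}
0<\cos^2\Theta-(q^+/c_2)^2<(\rho_1/\rho_2)\sin^2\Theta .
\end{equation}
Every weak reflected shock with $M_2<1$ occurs in a flat reflection.

\subsection{Free Boundary Problem and the Main Theorems}

The incident shocks affect the reflected flow only through state (1) and the paths $R^\pm(t)$ of the reflection points. These paths also trace out the walls.

\begin{prob}[Free Boundary Problem]\label{prob}
Let $R^\pm(t)$ be given, with $R^\pm(0)=O$. Find a curve $\Gamma(t)$ joining $R^+(t)$ and $R^-(t)$, and a solution $\Phi$ of \eqref{pf} in the region bounded by $\Gamma(t)$ and the walls $R^\pm([0,t])$, such that \eqref{RH} holds on the shock $\Gamma(t)$ and the slip condition holds on the walls.
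\end{prob}

The background corresponds to $R^\pm=tP^\pm$. Let $d(\xi)$ be the distance to $\{O,P^+,P^-\}$, and let $\chi_O$ be a cutoff function at $O$. For non-integer $a$, define
\[
\|f\|_{\mathcal K^l_a}=\sum_{j\le l}\|d^{\,j-a-1}\nabla^jf\|_{L^2(\Omega)},\qquad
\cW^l_a=\mathcal K^l_a\oplus\chi_O\{\text{polynomials of degree}<a\}.
\]
\emph{If $\Theta>\frac\pi2$, all objects are required to be symmetric about the $\xi_1$-axis. If $\Theta<\frac\pi2$, no symmetry of the solution is assumed.} A small $\alpha\in(0,\min\{\alpha_0,\frac13\})$ is fixed in \S4.1, and
\[
\cW:=\cW^4_{1+\alpha}\subset C^{1,\alpha}(\overline\Omega).
\]
Functions in $\cW$ are $C^2$ away from the corners and are $O(d^{1+\alpha})$ at $P^\pm$. This vanishing is our edge condition.

Let $y=(s,\xi)\in Q:=\R\times\Omega$ and $S=\R\times\Gamma$. Set $\bar\Psi=\varphi-\varphi_1$. Choose a smooth field $E_0$ near $\overline\Gamma$, transversal to $\Gamma$ and tangent to the walls. Let $E$ be $-E_0/(E_0\cdot\nabla\bar\Psi)$ times a cutoff function equal to $1$ near $\overline\Gamma$. A small function $v(s)\in\cW$ defines a domain and a potential on it by
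\begin{equation}\label{prof0}
\bz=e^s(1,\xi+vE),\qquad (\Phi-\Phi_1)(\bz)=e^s\big(\bar\Psi+(1+E\cdot\nabla\bar\Psi)v\big).
\end{equation}
We call $v$ the \emph{profile} of $\Phi$. Away from the shock, $v=(\Phi-\bar\Phi)/t$. Near the shock, $v$ is the displacement of the level sets of $(\Phi-\Phi_1)/t$. If $R^\pm\ne tP^\pm$, the profile is defined by the corrected formula \eqref{prof} below.

\begin{thm}[Reflection by a Curved Wedge]\label{thm1}
Let $\theta_{\rm w}$ be a subsonic wedge angle, with Chen--Feldman solution $\bar\Phi$. There is $N_0$ with the following property. Let the plane shock hit, at $t=0$, the wedge
\[
\{x_1\le0,\ |x_2|\le \mathsf w(-x_1)\},\qquad 0\le\mathsf w\in C^\infty([0,\infty)),\quad \mathsf w(0)=0,\quad \mathsf w'(0)=\tan\theta_{\rm w}.
\]
For every $N\ge N_0$, this initial-boundary value problem has an entropy solution on some interval $[0,t_0]$. It consists of states {\rm(0)} and {\rm(1)} and a solution of Problem \ref{prob} with $R^\pm(t)=(-\upsilon t,\pm\mathsf w(\upsilon t))$. Its profile is a $C^N$ function of $e^s\ge0$ with values in $\cW$, which vanishes at $e^s=0$. Moreover,
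\begin{equation}\label{est1}
|e^{-s}\bz(s,\xi)-(1,\xi)|+|\p\Phi(\bz(s,\xi))-\p\bar\Phi(1,\xi)|\le Ce^s .
\end{equation}
Any two solutions with such profiles coincide for small $t$.
\end{thm}

\begin{thm}[Global Stability]\label{thm2}
Let the background be any flat reflection satisfying \eqref{flat}, and let $s_1>0$. There are $\ve,C>0$ such that the following holds for $R^\pm(t)=(1+\mu)tP^\pm$ with $|\mu|\le\ve$.
\begin{enumerate}
\item[\rm(i)] Problem \ref{prob} has a self-similar solution, with profile $v_\mu\in\cW$ and $\|v_\mu\|_\cW\le C|\mu|$.
\item[\rm(ii)] Let $v^0$ be the profile of a solution on $0\le s\le s_1$ with $\delta:=\|v^0-v_\mu\|_{C^{11}([0,s_1];\cW)}\le\ve$. Then there is a solution for all $s\ge0$ whose profile $v$ equals $v^0$ on $[0,s_1/4]$ and satisfies
\begin{equation}\label{est2}
\sum_{j\le4}\|\p_s^j(v-v_\mu)(s)\|_{\cW}\le C\delta e^{-s/2}.
\end{equation}
It is the only solution with these properties.
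\end{enumerate}
\end{thm}

\begin{rem}
By \eqref{est2}, the density, the velocity, and the rescaled shock $\Gamma(t)/t$ converge uniformly, at corresponding points, at the rate $t^{-1/2}$. Part (i) is the structural stability found in \cite{E1}; the new statement is (ii). We give the data on a short time interval to avoid listing compatibility conditions. For example, let $\mu=0$ and add to the Cauchy data at $t=1$ any sufficiently small smooth perturbation supported in a given compact subset of $\Omega$. The classical local theory and finite propagation speed then provide $s_1$ and $v^0$.
\end{rem}

\begin{rem}
The incident shocks of a flat reflection may meet away from $\Omega$, which does not affect Problem \ref{prob}. For every $\gamma>1$ there are examples in which they do not meet. Let $\varkappa=\rho_1/\rho_2$ and $\tan^2\Theta=\varkappa^{\gamma-1}$. The half-lines from $P^\pm$ parallel to the $\xi_1$-axis are then admissible shocks between state (1) and the states with density $\varkappa\rho_1$ and velocities $-u_1(1,\pm\tan\Theta)$, which are tangent to the walls. Condition \eqref{flat} becomes
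\[
0<1-M_2^2<\varkappa^\gamma,\qquad M_2^2=\frac{2\varkappa^2(1-\varkappa^{2\gamma-2})}{(\gamma-1)(1-\varkappa^2)} .
\]
This holds on an interval of $\varkappa$, since $M_2^2$ runs from $0$ to $2$. For $\gamma=2$ the interval is $\frac13<\varkappa^2<\frac12$.
\end{rem}

\section{Mathematical Reformulation}

\subsection{Background Solutions near the Corners}

For coefficients, $O(d^\theta)$ will include the bounds $C_jd^{\theta-j}$ for spatial derivatives of order $j$. At each corner $P$,
\begin{equation}\label{conormal}
\bq-\bq(P)=O(d^{\alpha_0}).
\end{equation}
This follows from the $C^{1,\alpha_0}$ bound by subtracting the affine Taylor polynomial and applying the Schauder estimates on rescaled dyadic annuli. At $P^\pm$, one first takes $\bar\Psi$ as an independent variable, which turns \eqref{RH} into an oblique condition on a fixed side.

For functions on $Q$, let $\p=(\p_s,\nabla)$. Let $l$ be arclength on $\Gamma$, and let $\qt$ be the tangential component of $\bq$. Define
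\[
A(\zeta,\zeta)=\rho|\zeta'|^2-\frac{\rho}{c^2}(\zeta_0+\bq\cdot\zeta')^2,\qquad
V=a(\p_s+\qt\p_l),\qquad a=\frac{\rho-\rho_1}{q^--q^+}=\frac{\rho_1}{q^+}.
\]
A vector $\p_s+\mathbf e\cdot\nabla$ is future timelike for the Lorentzian form $A$ exactly when $|\mathbf e-\bq|<c$. Hence $\p_s$ and $V$ are future timelike.

Near $P=P^\pm$, take Cartesian coordinates $(X_1,X_2)$ centered at $P$, with $X_1$ along the wall. Let $\beta=(1-M_2^2)^{1/2}$ and
\[
\tau=s+\frac{M_2X_1}{c_2\beta^2},\qquad r(\cos\vt,\sin\vt)=\Big(\frac{X_1}{c_2\beta^2},\frac{X_2}{c_2\beta}\Big).
\]
The shock is $\vt=\omega+O(r^{\alpha_0})$, where $\tan\omega=\beta\tan\omega_0$. We multiply $\vt$ by a function $1+O(r^{\alpha_0})$ of $r$, so that $\Omega$ becomes exactly $\{0<\vt<\omega\}$ near $P$. Regard $A$ and $V$ as densities with respect to $r\,dr\,d\vt\,d\tau$ and $dr\,d\tau$. In the frame $(\p_\tau,\p_r,r^{-1}\p_\vt)$, up to the common factor $\rho_2\beta$, which we suppress,
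\begin{equation}\label{edge}
A=\diag(-1,1,1)+O(r^{\alpha_0}),\qquad V=\frac bk(\p_\tau+k\p_r)+O(r^{\alpha_0}),\qquad b=\frac{\rho_1}{\rho_2}\cot\omega .
\end{equation}
Here $0<k<1$, since $b>0$ and $V$ is future timelike. Condition \eqref{weak} is the non-obliqueness condition
\begin{equation}\label{nonobl}
b>\tan\omega .
\end{equation}
We call $(\tau,r,\vt)$ \emph{edge coordinates}. For a flat background we use instead the coordinates of \S4.3, which agree with these to first order. We extend $r$ to a smooth positive function on $\overline\Omega\setminus\{P^\pm\}$.

A \emph{time function} is a smooth extension $\tau=s+T(\xi)$ to $\overline Q$ with $A(d\tau,d\tau)<0$. There are time functions with $\operatorname{osc}T$ arbitrarily small. Indeed, multiply the local $T$ by a logarithmic cutoff $\eta$ with small support and small $r|\nabla\eta|$, and use the convexity of the timelike cone.

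\subsection{Coordinate Transformation}

We treat two cases together, each with a small parameter $\mu$.
\begin{itemize}
\item[(I)] The paths of Theorem \ref{thm1} are rescaled to $\mu^{-1}R^\pm(\mu t)$, again denoted by $R^\pm$. We put $\lambda(s)=\mu e^s$ and consider $s\le1$.
\item[(II)] $R^\pm=(1+\mu)tP^\pm$, and $\lambda(s)=\mu$.
\end{itemize}
Extend $R^\pm$ smoothly to negative arguments. Write $\xi=\xi^+P^++\xi^-P^-$, and set
\[
K(s,\xi)=\big(e^s,\;R^+(e^s\xi^+)+R^-(e^s\xi^-)\big).
\]
Then $e^{-s}K$ is a smooth function of $(\lambda,\xi)$, equal to $(1,\xi)$ at $\lambda=0$. The map $K$ sends the straight walls to the true walls, and $\R\times\{P^\pm\}$ to the world lines of the reflection points.

Next we normalize the problem at $P=P^\pm$. At the point $K(\tau,P)$, let $p_2(\tau)$ solve
\begin{equation}\label{state2}
(p_2-p_1)\cdot(1,\dot R)=0,\qquad p_2'\parallel\dot R,\qquad \big(J(p_2)-J(p_1)\big)\cdot(p_2-p_1)=0 .
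\end{equation}
Since \eqref{mu1} is nonzero, there is a unique solution near the background value, and it is smooth in $\lambda(\tau)$.

Pull back by $K$ the acoustic metric $J'(p_2)^{-1}$ and the covector $e^{-\tau}(p_2-p_1)$. Call the latter $\pi_\tau$. Choose vectors $\mathbf f_1,\mathbf f_2$ near their background values so that $\p_s,\mathbf f_1,\mathbf f_2$ are orthogonal with equal absolute lengths, and $\mathbf f_1$ is tangent to the wall. Define $\omega_\tau$ near $\omega$ by $\pi_\tau(\cos\omega_\tau\mathbf f_1+\sin\omega_\tau\mathbf f_2)=0$. Fix a smooth $\zeta_1(\vt)$, equal to $0$ near $0$ and to $1$ on $[\frac\omega2,\omega]$, and a cutoff $\zeta_2(r)$ at $r=0$. Set
\begin{gather*}
\vt_\tau=\vt+(\omega_\tau-\omega)\zeta_1(\vt),\qquad \mathbf r_\tau=r(\cos\vt_\tau\,\mathbf f_1+\sin\vt_\tau\,\mathbf f_2),\\
\Xi=\zeta_2\,(\mathbf r_\tau-\bar{\mathbf r}),\qquad \Psi'=\zeta_2\,(\pi_\tau\mathbf r_\tau-\bar\pi\bar{\mathbf r}),
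\end{gather*}
where bars denote values at $\lambda=0$, and the contributions of $P^+$ and $P^-$ are added. The profile is now defined by
\begin{equation}\label{prof}
\bz=K\big(y+\Xi+(0,vE)\big),\qquad (\Phi-\Phi_1)(\bz)=e^s\big(\bar\Psi+\Psi'+(1+E\cdot\nabla\bar\Psi)v\big).
\end{equation}
For $\mu=0$ this is \eqref{prof0}. The map $y\mapsto y+\Xi+(0,vE)$ is Lipschitz-close to the identity, and hence bi-Lipschitz. It preserves the walls and fixes the three edges. The right side of the second formula vanishes on $S$. Thus $\Phi=\Phi_1$ on the shock $\bz(S)$, and the shock passes through the reflection points.

\subsection{The Problem in the New Coordinates and Its Linearization}

We use the following spaces.
\[
\begin{array}{c|cccc}
l&0&1&2&3\\\hline
\cU_l&\{f\in H^1:f/r\in L^2\}&\cW^2_{1-\alpha}&\cW^3_{1+\alpha}&\cW\\
\cY_l&L^2&\cW^1_{-\alpha}&\cW^2_\alpha&\cW^3_\alpha
\end{array}
\]
Note that $\cU_{l-1}\subset\cY_l$. If $\cU_l=\cW^{l+1}_a$, let $\cZ_l$ be the product of $\cW^{l-1}_{a-2}$ and the trace spaces of $\cY_l$ on the three sides. Put $\cZ=\cZ_3$. Elements of $\cZ_l$ act on test functions by integration over the interior and over the sides.

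Let $\cM$ be the space of functions that belong to $\cW^3_\alpha$ away from $P^\pm$ and have uniformly bounded $H^3$ norms on the rescaled dyadic annuli around $P^\pm$. By the product rules in $H^3$ on these annuli, $\cM$ is a Banach algebra on which smooth functions act smoothly. Also $\cY_3\subset\cM$ and $\cM\cY_l\subset\cY_l$. For $\bF=(F^0,\dots,F^4)$, define
\[
\hat u=(u_s,\nabla u,r^{\alpha-1}u),\qquad
\langle\cD\bF,w\rangle=\int_Q\sum_{i=0}^3F^i\hat w_i+\int_SF^4w .
\]

\begin{defn}\label{def-adm}
A $5\times4$ matrix $H(y)$ is \emph{$\ve$-admissible} on an $s$-interval if $|H|+|H_s|+d|\nabla H|\le\ve$, the block $(H^{ij})_{i,j\le2}$ is symmetric, and in edge coordinates this block equals
\[
\diag(-h_1,h_1,h_2)+H',\qquad |H'|+r|\p H'|\le\ve r^\alpha .
\]
Here $h_i=h_i(\tau,\vt)$ has $C^1$ norm at most $\ve$, and $h_1=h_2$ is independent of $\vt$ for $\vt\ge\frac\omega2$.
\end{defn}

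A variation $\dot v$ of the profile changes $\Phi$, at fixed $\bz$, by $e^s\varsigma\dot v$, where
\[
\varsigma=1+E\cdot\nabla\bar\Psi-e^{-s}(\p\Phi-p_1)\cdot\p_v\bz .
\]
At the background, $\varsigma=1$. For a test function $w$, define $\zeta$ by $\zeta\circ\bz=e^{-2s}\varsigma w$, and set
\begin{equation}\label{defP}
\langle\cP(v),w\rangle=-\int_{\bz(Q)}\zeta\di J+\int_{\rm walls}\zeta\,J\cdot\boldsymbol\nu+\int_{\bz(S)}\zeta\,\big(J-J(p_1)\big)\cdot\boldsymbol\nu ,
\end{equation}
with $J=J(\p\Phi)$. A small $v$ is the profile of a solution of Problem \ref{prob} if and only if $\cP(v)=0$. The entropy condition holds by continuity.

\begin{lem}\label{lem-P}
For small $\lambda$ and $v$, the following hold.
\begin{enumerate}
\item[\rm(i)] $\cP(v)=\cD\bF(\lambda,\hat v)$. Here $\bF(\lambda,U)$ is a smooth function of $U$ and of finitely many coefficients, each of which is a smooth function of $\lambda$ with values in $\cM$.
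\item[\rm(ii)] $\cP(v)=\mathbb P(\lambda,v,v_s,v_{ss})$, where $\mathbb P$ is a smooth map from a neighborhood of $0$ in $\R\times\cW\times\cW\times\cW$ to $\cZ$, and $\mathbb P(0)=0$.
\item[\rm(iii)] With $\mathsf D=\p_s+\bq\cdot\nabla$, the linearization $Lu=\cD(\bF_U(0,0)\hat u)$ is
\begin{equation}\label{L}
\langle Lu,w\rangle=\int_Q\Big(\rho\nabla u\cdot\nabla w-\frac\rho{c^2}(\mathsf Du+u)(\mathsf Dw-2w)\Big)+\int_S\big(a(u_s+2u)+\p_l(a\qt u)\big)w .
\end{equation}
\item[\rm(iv)] If $|\lambda|+\|U\|_{\cY_3}+\|U_s\|_{\cY_3}\le\ve$ on an interval, then $\bF_U(\lambda,U)-\bF_U(0,0)$ is $C\ve$-admissible there.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Write $-\gamma^{-1}\rho(\p\Phi)^\gamma\det D\bz=e^{3s}\mathcal L$. Then $\mathcal L$ is a function of $\hat v$ of the stated form, because the only unbounded coefficient, $\nabla E$, occurs in the product $v\nabla E=(r^{1-\alpha}\nabla E)\hat v_3$. The first variation of $\int e^{3s}\mathcal L$ in the direction $e^{-3s}w$ is
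\[
\int_{\bz(Q)}J\cdot\p\zeta-\int_{\bz(S)}\gamma^{-1}\rho^\gamma\,e^{-3s}w\,\p_v\bz\cdot\boldsymbol\nu .
\]
By the divergence theorem, this differs from \eqref{defP} by an integral over $S$ of $w$ times a function of the stated form. This proves (i), with $F^i=\p\mathcal L/\p\hat v_i$ for $i\le2$.

(ii) The difference $\bF(\lambda,\hat v)-\bF(\lambda,0)$ lies in $\cM\cY_3\subset\cY_3$, and so does its $s$-derivative. It remains to consider $v=0$. Near $P=P^\pm$,
\begin{equation}\label{jet}
y+\Xi=(\tau,P)+\mathbf r_\tau+O(r^{1+\alpha_0}),\qquad \bar\Psi+\Psi'=\pi_\tau\mathbf r_\tau+O(r^{1+\alpha_0}).
\end{equation}
Hence $\p\Phi=p_2(\tau)+O(r^{\alpha_0})$, smoothly in $\lambda$. By \eqref{state2}, the residuals are $O(r^{\alpha_0-1})$ in the interior and $O(r^{\alpha_0})$ on the sides. At $O$ we use \eqref{conormal}; constants in the wall data are allowed there. So $\cP(0)\in\cZ$, smoothly in $\lambda$.

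(iii) The residuals in \eqref{defP} vanish at the background, so only their variations contribute. In self-similar variables, \eqref{pf} reads $\p_s(e^{2s}\rho)+\di(e^{2s}\rho\bq)=0$. The variations are $\dot\bq=\nabla u$ and $\dot\rho=-\rho c^{-2}(\mathsf Du+u)$. The shock moves by $\eta=-u/(q^--q^+)$ along $\bn$. The jump of the mass current is a divergence-free field, equal on $S$ to the tangent field $\mathbf j=e^{2s}(\rho-\rho_1)(\p_s+\qt\p_l)$. The displacement therefore changes its flux by $-\di_S(\eta\mathbf j)=e^{2s}(a(u_s+2u)+\p_l(a\qt u))$. Integration by parts gives \eqref{L}.

(iv) The principal block is the Hessian of $\mathcal L$ in $\p v$, so it is symmetric. Replace $\p v$ by $\p v+\epsilon\theta$, and put $\tilde\theta=\theta(D\bz)^{-1}$. This multiplies $\det D\bz$ by $n=1+\epsilon\tilde\theta\cdot\p_v\bz$, and adds $\epsilon n^{-1}e^s\varsigma\tilde\theta$ to $\p\Phi$. So the Hessian is the quadratic form
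\[
\theta\mapsto e^{-s}\varsigma^2\det D\bz\;J'(\p\Phi)(\tilde\theta,\tilde\theta).
\]
For $U=0$, by \eqref{jet} and the choice of $\mathbf f_i$, this equals $C(\tau)\diag(-n_1,n_1,n_1^{-1})+O(r^{\alpha_0})$ with $n_1=\p_\vt\vt_\tau$. Both parts are smooth in $\lambda$, and $n_1=1$ for $\vt\ge\frac\omega2$. Finally, $U$ contributes only to $H'$, because $|U|+r|\nabla U|\le Cr^\alpha\|U\|_{\cY_3}$ near $P^\pm$.
\end{proof}

For $\sigma\in\R$, let $\|\cdot\|_{j;X}$ be the norm of $H^j_\sigma(X)=e^{\sigma s}H^j(\R;X)$. Put
\[
|\bF|_n=\sum_{l=0}^3\|\bF\|_{n-l;\cY_l},
\]
and let $|\cdot|_n^0$ be the same norm with $\sigma=0$. The frequency cutoff $\Pi_\nu=e^{\sigma s}\mathbf 1_{\{|D_s|\le\nu\}}e^{-\sigma s}$ is an orthogonal projection in $H^j_\sigma(X)$. It commutes with $\p_s$ and with all $s$-independent operators.

\begin{thm}\label{thm-lin}
For each $s_*>0$ there is $\sigma_0>0$ with the following property. Suppose that $\sigma\ge\sigma_0$, or that the background is flat and $\sigma=-\frac12$. Let $m\ge8$. Then there are $\ve,C>0$ such that:
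\begin{enumerate}
\item[\rm(i)] Let $H$ be $\ve$-admissible on $(-\infty,s_2)$. Let $u$ be of class $H^2_\sigma(\cW)$ on that interval and satisfy $Lu+\cD(H\hat u)=0$. Then $u=0$ for $s<s_2-s_*$. For $\sigma=-\frac12$, $s_*$ is to be replaced by a constant depending on the background.
\item[\rm(ii)] Let $H=H_a+H_b$ be $\ve$-admissible on $\R$, with $\|H_a\|_{W^{m,\infty}(\R;\cM)}+|H_b|^0_m\le\ve$. For each $\nu\ge1$, the map $u\mapsto Lu+\Pi_\nu\cD(H\hat u)$ is an isomorphism from $\Pi_\nu H^0_\sigma(\cW)$ onto $\Pi_\nu H^0_\sigma(\cZ)$. If the image of $u$ is $\Pi_\nu(f+\cD\bF)$, then
\begin{equation}\label{lin-est}
|\hat u|_{m-1}\le C\big(\|f\|_{m;\cZ}+|\bF|_m\big),
\end{equation}
with $C$ independent of $\nu$.
\end{enumerate}
\end{thm}

\section{Linear Stability: Proof of Theorem \ref{thm-lin}}

\subsection{The Stationary Operators}

Define $L_z$ by $L(e^{zs}f)=e^{zs}L_zf$. This is an elliptic boundary value problem on $\Omega$. By \eqref{edge}, its model at $P^\pm$ is the Laplacian with $f_\vt=0$ on $\vt=0$ and $r^{-1}f_\vt+bf_r=0$ on $\vt=\omega$. The exponents $\varpi$ of the homogeneous solutions $r^\varpi\cos\varpi\vt$ solve $\varpi(b\cos\varpi\omega-\sin\varpi\omega)=0$. They are
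\[
0\quad\text{(simple)},\qquad (\arctan b+j\pi)/\omega\quad(j\in\mathbb Z).
\]
By \eqref{nonobl}, none lies in $(0,1]$.

At $O$ we have $\bq=0$, and the model is the Neumann problem. Its exponents are $j\pi/(2\Theta)$, and $0$ is double. If $\Theta>\frac\pi2$, only even $j$ count, by symmetry. Again none lies in $(0,1]$. We fix $\alpha$ so small that no exponent of either parity lies in $[1-\alpha,1+\alpha]$.

We use Kondrat'ev's theory \cite[Chapter 6]{KMR} in the following form. An elliptic problem whose coefficients stabilize at the corners as in \eqref{conormal} is Fredholm on $\mathcal K^l_a$, $l\ge2$, if no exponent has real part $a$. Its index does not depend on $l$. As $a$ increases, the index drops by the total multiplicity of the exponents crossed.

\begin{lem}\label{lem-ell}
For $l=1,2,3$ and $z\in\mathbb C$, the operator $L_z:\cU_l\to\cZ_l$ is Fredholm of index zero. It is invertible for real $z\ge0$.
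\end{lem}

\begin{proof}
1. Let $n$ be the number of corners: $n=3$, or $n=2$ modulo symmetry. For a small negative weight, the conormal problem has index $n$. Indeed, by self-adjointness its indices at opposite small weights have sum $0$, and their difference is $2n$. Now switch on the tangential term on $\Gamma$. No exponent at $P^\pm$ enters $(-1,0)$, since $\omega<\frac\pi2$. So $L_z$ also has index $n$.

Crossing the exponent $0$ lowers the index by $2$ at $O$ and by $1$ at each other corner, which gives $-1$. Adding the constants at $O$ gives $0$. There are no further exponents up to $1+\alpha$. For the weight $1+\alpha$, we add as many linear functions to the domain as constants on the walls to the target. So the index remains $0$.

2. Let $L_zf=0$, with $z\ge0$ and $f$ real. Put $\theta=\frac{z+2}{z+1}$. By \eqref{L},
\[
\int_\Omega\Big(\rho\nabla f\cdot\nabla w-\frac{\rho}{c^2}\big(\bq\cdot\nabla f+(z+1)f\big)\big(\bq\cdot\nabla w-(z+2)w\big)\Big)+\int_\Gamma\big((z+2)af+(a\qt f)'\big)w=0,
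\]
where $'=\p_l$. Take $w=|f|^{\theta-1}f$. Since $f(P^\pm)=0$, integration by parts on $\Gamma$ gives
\begin{multline}\label{maxp}
\theta\int_\Omega\rho|f|^{\theta-1}\Big(|\nabla f|^2-\frac{(\bq\cdot\nabla f)^2}{c^2}+\frac{(z+1)^2}{c^2}f^2\Big)\\
+(z+2)\int_\Gamma\Big(a+\frac{(a\qt)'}{2z+3}\Big)|f|^{\theta+1}=0 .
\end{multline}
Since $\nabla\bq_1=-I$, we have $\qt'=-1+\kappa q^-$ and $(q^-)'=-\kappa\qt$. Differentiating the relations $\rho q^+=\rho_1q^-$ and $\frac{\rho^{\gamma-1}}{\gamma-1}+\frac12(q^+)^2=\frac{\rho_1^{\gamma-1}}{\gamma-1}+\frac12(q^-)^2$ gives
\[
\frac{a'}a=-\frac{(q^+)'}{q^+}=\frac{(q^-)^2-c^2}{c^2-(q^+)^2}\,\frac{(q^-)'}{q^-}.
\]
Therefore, as $\kappa\ge0$ and $\qt^2<c^2-(q^+)^2$,
\[
(a\qt)'=-a+\frac{\kappa a}{q^-}\Big((q^-)^2-\big((q^-)^2-c^2\big)\frac{\qt^2}{c^2-(q^+)^2}\Big)\ge-a .
\]
Both integrands in \eqref{maxp} are thus nonnegative, and $f=0$.
\end{proof}

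For $f\in\cZ$, let $g=L_0^{-1}f$, and let $\bF_f$ be $\bF_U(0,0)\hat g$ with its component $F^0$ replaced by $0$. Then
\begin{equation}\label{repr}
f=\cD\bF_f,\qquad\|\bF_f\|_{\cY_3}\le C\|f\|_\cZ .
\end{equation}
Applied at each $s$, this holds also when $f$ depends on $s$.

\subsection{The Multiplier}

Fix a time function, and use the coordinates $(\tau,\xi)$. Let $u\in H^2_\sigma(\cW)$. With $r_1$ small, define on each slice $\tau={\rm const}$
\begin{gather*}
\se=\int_\Omega\Big(|\p u|^2+\frac{u^2}{r^2}\Big),\qquad
\sn_0=\int_{r<r_1}\frac{u^2+u_\vt^2}{r^3}+\int_\Gamma\Big((Vu)^2+\frac{u^2}{r^2}\Big),\\
\sn_1=\int_\Omega r^{\alpha-1}|\p u|^2+\int_\Gamma|\p u|^2,\qquad \sn=\se+\sn_0+\sn_1 .
\end{gather*}
From now on, $\varpi$ denotes a \emph{weight}: $\varpi=\psi(\tau)e^{-2\sigma\tau}$, with $\psi\ge0$ bounded, Lipschitz, and nonincreasing. A \emph{multiplier} is an $s$-independent operator $M=X+\ell$, where the vector field $X$ is tangent to the walls and parallel to $\p_s$ near $O$, and
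\[
|X|+r|\nabla X|+r|\ell|+r^2|\nabla\ell|\le C .
\]
In the estimates, $c_0$ denotes a small positive constant.

Integrating the term $u\,\mathsf Dw$ in \eqref{L} by parts, we obtain
\begin{equation}\label{L2}
\langle Lu,w\rangle=\int_Q\big(A(\p u,\p w)+(\mathbf b\cdot\p u+b_0u)w\big)+\int_S(Vu+a_0u)w,
\end{equation}
with $|\mathbf b|\le C$ and $|b_0|+|a_0|\le Cd^{\alpha_0-1}$. For $w=\varpi Mu$, the terms with $\mathbf b$ and $b_0$ are bounded by $C\int\varpi\se\,d\tau$, by Hardy's inequality at $O$. For any symmetric $G$, integration by parts along $X$ gives
\begin{equation}\label{id}
\int_QG\big(\p u,\p(\varpi Mu)\big)=\int_Q(-\varpi'\mathsf E+\varpi\mathsf B)+\frac12\int_S\varpi\,(X\cdot\bn)\,G(\p u,\p u),
\end{equation}
where the index $0$ refers to $\tau$, and
\begin{align*}
\mathsf E&=-G^{0j}u_j\,Mu+\tfrac12X^0G(\p u,\p u),\\
\mathsf B&=G^{ij}u_j(\p_iX^n\,u_n+u\,\p_i\ell)+\big(\ell G^{ij}-\tfrac12\p_n(X^nG^{ij})\big)u_iu_j .
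\end{align*}

We need two facts at the edge. First, put
\[
\sh_\theta(f)=\int_0^\omega\big(f_\vt^2-\tfrac14f^2\big)d\vt+\theta bf(\omega)^2 .
\]
We have $\int_0^\omega(f_\vt^2-f^2)+f(\omega)^2\tan\omega=\int_0^\omega(f_\vt+f\tan\vt)^2\ge0$. So \eqref{nonobl} yields
\begin{equation}\label{poinc}
\sh_{1/4}(f)\ge c_0\|f\|^2_{H^1(0,\omega)},\qquad \sh_{1/2}(f)\ge\int_0^\omega\big(\tfrac12f_\vt^2+\tfrac14f^2\big)d\vt .
\end{equation}
These inequalities take the place of the barrier in \cite{CCX}.

Second, let $g(\vt)$ be smooth and constant on $[0,\frac\omega2]$, and set
\[
M_g=g\,\p_r+\frac{g'}r\p_\vt+\ell_g,\qquad \ell_g=\frac{g+g''}{2r}.
\]
Let $G=\diag(-h_1,h_1,h_2)$ have the structure in Definition \ref{def-adm}. Then
\[
\mathsf B=(g+g'')h_2\,r^{-3}u_\vt^2+u\,G(\p u,\p\ell_g).
\]
For $\vt\le\frac\omega2$ this is a direct computation with $g\p_r+g/(2r)$. For $\vt\ge\frac\omega2$ it holds because $X=\nabla(rg)$ and $\ell_g=\frac12\Delta(rg)$. Integrating the term $uu_r$ by parts in $r$, we conclude that
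\begin{equation}\label{model}
\Big|\int_{r<r_1}\mathsf B\Big|\le C\sup(|h_1|+|h_2|)\,(\sn_0+\se).
\end{equation}
Thus the uncontrolled quantity $r^{-1}(u_\tau^2+u_r^2)$ does not appear. This is the purpose of the normalization in \S3.2.

\begin{lem}\label{lem-M1}
There is a multiplier $M_1$, equal to $M_g+r^\alpha\p_r+\frac12r^{\alpha-1}$ near $P^\pm$ for some $g$, such that for all weights
\[
\langle Lu,\varpi M_1u\rangle\ge\int\big(\varpi(c_0\sn_1-C\sn_0-C\se)-C|\varpi'|\se\big)d\tau .
\]
\end{lem}

\begin{proof}
Take $g=0$ on $[0,\frac\omega2]$ and $g'(\omega)=1$. Extend $M_1$ so that $X\cdot\bn\ge c_0$ on $\Gamma$. For $G=\diag(-1,1,1)$, the part $r^\alpha\p_r+\frac12r^{\alpha-1}$ gives
\[
\mathsf B=r^{\alpha-1}\Big(\frac\alpha2(u_\tau^2+u_r^2)+\Big(1-\frac\alpha2\Big)\frac{u_\vt^2}{r^2}-\frac{1-\alpha}{2r}uu_r\Big)\ge c_0r^{\alpha-1}|\p u|^2-Cr^{-3}u^2 .
\]
The part $M_g$ is bounded by \eqref{model}. The remainder in \eqref{edge} contributes at most $Cr^{\alpha_0-1}(|\p u|^2+r^{-2}u^2)$. This is absorbed up to $C\se$, because $\alpha_0>\alpha$. Away from $P^\pm$, the integral of $|\mathsf B|$ is at most $C\se$. Also $\int_\Omega|\mathsf E|\le C\se$.

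On $S$ we have $A(\p u,\p u)\ge c_0|\p u|^2-C(Vu)^2$, because $V$ is timelike. So the boundary term in \eqref{id} gives the second part of $\sn_1$. It also absorbs $(Vu+a_0u)M_1u$, up to $C\sn_0$.
\end{proof}

\begin{lem}\label{lem-M0}
There is a multiplier $M_0$, equal to $\p_\tau+(k+O(r^{\alpha_0}))\p_r+\frac k{2r}$ near $P^\pm$, such that for all weights with $\sigma>0$ and all $\delta>0$,
\[
\langle Lu,\varpi M_0u\rangle\ge\int\big(c_0|\varpi'|\se+\varpi(c_0\sn_0-\delta\sn_1-C_\delta\se)\big)d\tau .
\]
The constants do not depend on the weight, and $c_0$ does not depend on $\delta$.
\end{lem}

\begin{proof}
Near $P^\pm$, let $X=\p_\tau+k(r)\p_r$, with $k(r)$ chosen so that $X$ is exactly parallel to $V$ on $S$. Using a partition of unity, extend $X$ to a future timelike field that is tangent to the walls, is a positive multiple of $V$ on $S$, and equals $\p_s$ near $O$. Let $\ell=k/(2r)$.

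In $\{r<r_1\}$, first omit the $O(r^{\alpha_0})$ terms. With $f=r^{1/2}u$,
\begin{align*}
r\mathsf E&=\tfrac12(f_\tau^2+f_r^2)+kf_\tau f_r+\frac1{2r}\big(u_\vt^2-\tfrac14u^2\big)-\tfrac14\p_r(u^2),\\
r\mathsf B&=\frac k{r^2}\big(u_\vt^2-\tfrac14u^2\big)-\p_r\Big(\frac{ku^2}{4r}\Big),\\
Vu\,M_0u&=\frac bk(Xu)^2+X\Big(\frac{bu^2}{4r}\Big)+\frac{bk}{4r^2}u^2\qquad\text{on }S.
\end{align*}
By the edge condition, the $r$-derivatives contribute nothing at $r=0$. After integration by parts, the angular and boundary terms combine to $\sh_{1/2}(u)/(2r)$ in the coefficient of $|\varpi'|$. In the coefficient of $\varpi$, they combine to $k\sh_{1/4}(u)/r^2$. By \eqref{poinc} and $k<1$, these two coefficients control the parts of $\se$ and $\sn_0$ over $\{r<r_1\}$, up to $C\int_0^\omega u(r_1,\vt)^2d\vt$.

The omitted terms change the first coefficient by a relative amount $O(r_1^{\alpha_0})$. We fix $r_1$ so that this is absorbed. Together with $a_0$, they change the second coefficient by at most $\delta(\sn_0+\sn_1)+C_\delta\se$. Here we use that $X\parallel V$ exactly, so that the errors on $S$ involve only $Vu$ and $u$.

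In $\{r>r_1\}$, we have $\mathsf E\ge c_0|\p u|^2-Cu^2$, since $X$ and $d\tau$ are timelike. There also $|\mathsf B|\le C(|\p u|^2+u^2)$, and $Vu\,M_0u\ge c_0(Vu)^2-Cu^2$ on $S$. By the trace inequality, the claim follows up to the term $-C\int|\varpi'|\,\|u\|_{L^2}^2$. Finally,
\[
\int|\varpi'|\,\|u\|_{L^2}^2\,d\tau=2\int_Q\varpi uu_\tau\le C\int\varpi\se\,d\tau.\qedhere
\]
\end{proof}

\subsection{Flat Reflections}

\begin{lem}\label{lem-flat}
Let the background be flat, and let $\sigma=-\frac12$. There are a time function and a multiplier $M_0$, equal to $\p_\tau+k\p_r+\frac k{2r}+O(r)\p+O(1)$ near $P^\pm$, such that for all weights
\[
\langle Lu,\varpi M_0u\rangle\ge c_0\int e^{\tau}\big(|\psi'|\se+\psi(\se+\sn_0)\big)d\tau .
\]
\end{lem}

\begin{proof}
We divide the proof into three steps.

1. Normalize $c_2=\rho_2=1$. With $\phi=tu$ and $\zeta=t^{-2}w$, formula \eqref{L} becomes
\[
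\langle Lu,w\rangle=\int(-\phi_t\zeta_t+\nabla\phi\cdot\nabla\zeta)\,dt\,dx+a\int_{x_1=q^+t}(\phi_t+q^+\phi_{x_1})\zeta\,dt\,dx_2 .
\]
Let $e^{2\tau}=(t^2-|x|^2)/\beta^2$. The level sets of $\tau$ are hyperbolic planes, on which $\xi$ is the Klein coordinate. So $\Omega$ is a geodesic triangle. Let $(r,\vt)$ be geodesic polar coordinates at $P^\pm$, and let $2r_0$ be the hyperbolic length of $\Gamma$. The axis is perpendicular to $\Gamma$ at its midpoint. Hence the two sectors $\{0<r<r_0,\ 0<\vt<\omega\}$ lie in $\Omega$ and are disjoint, and their sides cover $\Gamma$. Put
\[
\sC=\cosh(r_0-r),\qquad\sS=\sinh(r_0-r),\qquad\varrho=\sinh r,\qquad\eta=\coth r .
\]
In the sectors, define
\[
X=\sC\p_\tau+\sS\p_r,\qquad \ell=\tfrac12(\sC+\eta\sS)=\frac{\sinh r_0}{2\varrho}.
\]
Outside them, define $X=\p_\tau$ and $\ell=\frac12$. Both $X$ and $\ell$ are Lipschitz across $r=r_0$.

On the shock, $e^{-\tau}X$ is a constant multiple of $\p_t+q^+\p_{x_1}$. Write $\zeta=e^{-\tau}\tilde w$. Up to the factor $\beta$, and with the hyperbolic gradient and measures,
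\begin{equation}\label{Lh}
\langle Lu,w\rangle=\int_Q(-\phi_\tau\tilde w_\tau+\phi_\tau\tilde w+\nabla\phi\cdot\nabla\tilde w)+a\int_S(X\phi)\tilde w .
\end{equation}
Comparison with \eqref{edge} gives $b=a\sinh r_0$ and $k=\tanh r_0$. We take $\tilde w=\tilde\varpi(X\phi+\ell\phi)$ with $\tilde\varpi=\psi e^{-\tau}$. Then $w$ is a positive constant times $\psi e^\tau M_0u$, with $M_0$ of the stated form.

2. Apply \eqref{id}, and integrate the term $\tilde\varpi\ell\phi\phi_\tau$ by parts in $\tau$. The interior part of \eqref{Lh} becomes $\int(-\tilde\varpi'\mathsf E+\tilde\varpi\mathsf B)$, where $-\tilde\varpi'=(|\psi'|+\psi)e^{-\tau}$. Outside the sectors,
\[
\mathsf E=\tfrac12(\phi_\tau^2+|\nabla\phi|^2)+\tfrac12\phi\phi_\tau+\tfrac14\phi^2,\qquad \mathsf B=\tfrac12(\phi_\tau^2+|\nabla\phi|^2).
\]
So this region gives the required bound. In the sectors, let
\[
\sQ(x,y)=\frac\sC2(x^2+y^2)+\sS xy\ge\frac{y^2}{2\sC}.
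\]
This form is positive definite, and
\[
\mathsf E=\sQ(\phi_\tau,\phi_r)+\frac{\sC\phi_\vt^2}{2\varrho^2}+\ell\phi\phi_\tau+\frac\ell2\phi^2,\qquad
\mathsf B=\frac{2\ell\phi_\vt^2}{\varrho^2}-\eta\ell\phi\phi_r .
\]
Set $f=\varrho^{1/2}e^{-\tau/2}\phi$. Using $\eta\sC+\sS=\cosh r_0/\varrho$ and $\eta^2=1+\varrho^{-2}$, we find
\begin{align*}
e^{-\tau}\varrho\,\mathsf E&=\sQ(f_\tau+f,f_r)+\frac{\sC}{2\varrho^2}\big(f_\vt^2-\tfrac14f^2\big)-\p_r\Big(\frac{\cosh r_0}{4\varrho}f^2\Big),\\
e^{-\tau}\varrho\,\mathsf B&=\frac{2\ell}{\varrho^2}\big(f_\vt^2-\tfrac14f^2\big)-\p_r\Big(\frac{\ell\eta}2f^2\Big).
\end{align*}
Since $-\p_r(\ell\sS)=2\ell^2$ and $\sS(r_0)=0$, the boundary part of \eqref{Lh} equals
\[
\int_S\Big(a\tilde\varpi(X\phi)^2+(|\psi'|+\psi)\frac{b\,\sC}{4\varrho^2}f^2+\psi\frac{b\,\ell}{2\varrho^2}f^2\Big).
\]
In the term $\psi\sQ(f_\tau+f,f_r)$ we also use
\[
\sQ(f_\tau+f,f_r)=\sQ(f_\tau,f_r)+\sC f^2+\tfrac12\p_\tau(\sC f^2)+\tfrac12\p_r(\sS f^2).
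\]
Each sector therefore contributes $\int(|\psi'|I_1+\psi I_2)\,d\tau$, in addition to the term with $(X\phi)^2$. Here, with $I_0=\frac12\coth r_0\int_0^\omega f(r_0,\vt)^2d\vt$,
\begin{align*}
I_1&=\iint\Big(\sQ(f_\tau+f,f_r)+\frac\sC2f^2\Big)dr\,d\vt+\int\frac{\sC\,\sh_{1/2}(f)}{2\varrho^2}dr-\frac12I_0,\\
I_2&=\iint\big(\sQ(f_\tau,f_r)+\sC f^2\big)dr\,d\vt+\int\frac{\sC\,\sh_{1/2}(f)+4\ell\,\sh_{1/4}(f)}{2\varrho^2}dr-I_0 .
\end{align*}

3. It remains to absorb $I_0$. We have $\sC\ge1$ and $\sS/\sC^2\le\frac12$. By the edge condition and Young's inequality,
\begin{align*}
I_0&=\iint\p_r\Big(\frac{\eta f^2}{2\sC}\Big)=\iint\Big(\frac\eta\sC ff_r-\frac{f^2}{2\sC\varrho^2}+\frac{\eta\sS}{2\sC^2}f^2\Big)\\
&\le\iint\Big(\frac{12}{13}\,\frac{f_r^2}{2\sC}+\Big(\frac12+\frac\eta4+\frac{\eta^2}{24}\Big)f^2\Big)
\le\iint\Big(\frac{12}{13}\,\frac{f_r^2}{2\sC}+\Big(1+\frac1{8\varrho^2}-\frac{\eta^2}{24}\Big)f^2\Big).
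\end{align*}
The last step is $(\eta-3)^2\ge0$. By \eqref{poinc}, the term with $\sh_{1/2}$ is at least $\iint(2f_\vt^2+f^2)/(8\varrho^2)$. Hence both $I_1$ and $I_2$ are at least
\[
c_0\iint\big(f_\tau^2+f_r^2+\eta^2(f^2+f_\vt^2)\big)dr\,d\vt .
\]
This controls the part of $e^\tau\se$ over the sector. The terms with $\sh_{1/4}$ and $(X\phi)^2$ have not been used, and they give the control of $e^\tau\sn_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-lin}}

We divide the proof into five steps.

\smallskip
1. \emph{Coercivity.} Let $M=M_0+\ve_1M_1$ with $\ve_1>0$ small. In the general case, choose a time function with $\operatorname{osc}T<s_*$, and use Lemmas \ref{lem-M1} and \ref{lem-M0}. Take $\delta\ll\ve_1$, and then take $\sigma_0$ large, noting that $|\varpi'|=e^{-2\sigma\tau}(|\psi'|+2\sigma\psi)$. For $\sigma=-\frac12$, use Lemmas \ref{lem-M1} and \ref{lem-flat}. In both cases,
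\begin{equation}\label{coer}
\langle Lu,\varpi Mu\rangle\ge c_0\int e^{-2\sigma\tau}(|\psi'|\se+\psi\sn)\,d\tau .
\end{equation}
Near $P^\pm$, we have $M=\p_\tau+M_{k+\ve_1g}+O(r^\alpha)\p+O(r^{\alpha-1})$.

\smallskip
2. \emph{Perturbations and sources.} Let $F=(F^0,F^1,F^2)$. Integrating $\varpi F^iX\p_iu$ by parts along $X$ gives
\begin{equation}\label{src0}
\Big|\int_QF^i\p_i(\varpi Mu)\Big|\le C\int_Q\Big(\varpi|XF|+\Big(\frac\varpi r+|\varpi'|\Big)|F|\Big)\Big(|\p u|+\frac{|u|}r\Big)+C\int_S\varpi|F||\p u| .
\end{equation}
Near $O$, $XF$ involves only $F_s$. Since $2\alpha\le1-\alpha$, the quantity $\sn$ controls $\|r^{-\alpha}(|\p u|+|u|/r)\|_{L^2}^2$. Also, $\cY_1$ has traces in $L^2(\Gamma)$. So, for $\psi=1$,
\begin{equation}\label{src}
|\langle\cD\bF,\varpi Mu\rangle|\le C\big(\|\bF\|_{1;\cY_0}+\|\bF\|_{0;\cY_1}\big)\Big(\int\varpi\sn\,d\tau\Big)^{1/2}.
\end{equation}

If $H$ is $\ve$-admissible, then for every weight
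\begin{equation}\label{pert}
|\langle\cD(H\hat u),\varpi Mu\rangle|\le C\ve\int(|\varpi'|\se+\varpi\sn)\,d\tau .
\end{equation}
For the principal block this follows from \eqref{id}. Indeed, the diagonal part paired with $M_{k+\ve_1g}$ is bounded by \eqref{model}, and all other terms of $\mathsf B$ are at most $C\ve r^{\alpha-1}(|\p u|^2+r^{-2}u^2)$. For $F^i=H^{i3}r^{\alpha-1}u$, $i\le2$, use \eqref{src0}. The last two rows of $H$ multiply $\varpi Mu$ itself, and they are bounded directly. Thus, for small $\ve$, \eqref{coer} remains true with $Lu+\cD(H\hat u)$ in place of $Lu$.

\smallskip
3. \emph{Proof of} (i). Let $\tau_2<s_2+\min T$. Take $\psi>0$ on $(-\infty,\tau_2)$ and $\psi=0$ afterwards. The weight is supported where the equation holds. By Step 2, $u=0$ for $\tau<\tau_2$. Hence $u=0$ for $s<s_2-\operatorname{osc}T$.

\smallskip
4. \emph{Proof of} \eqref{lin-est}. By \eqref{repr}, we may take $f=0$. Let $n=m-1$. For $j\le n$, put $\mathbf C_j=\p_s^j(H\hat u)-H\p_s^j\hat u$. We claim that
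\begin{equation}\label{prod}
|H\hat u|_n+\|\mathbf C_j\|_{1;\cY_0}+\|\mathbf C_j\|_{0;\cY_1}\le C\ve|\hat u|_n .
\end{equation}
Each term to be estimated in $H^0_\sigma(\cY_l)$ has the form $\p_s^iH\,\p_s^{i'}\hat u$, with $i+i'\le m-l$ and $i'\le n-l$. For $H_a$, and for $H_b$ with $i\le m-4$, the first factor lies in $L^\infty(\cM)$. Otherwise $i'\le3\le m-5$. Then the second factor lies in $e^{\sigma s}L^\infty(\cY_3)$, and the first lies in $L^2(\cY_l)$. This proves \eqref{prod}.

The function $u_j=\p_s^ju$ lies in $H^2_\sigma(\cW)$, because its frequencies are bounded. It satisfies
\[
Lu_j+\Pi_\nu\cD(H\hat u_j)=\Pi_\nu\cD(\p_s^j\bF-\mathbf C_j).
\]
Test this with $e^{-2\sigma\tau}Mu_j=e^{-2\sigma s}(e^{-2\sigma T}Mu_j)$. Since $M$ is independent of $s$, the function in parentheses is in the range of $\Pi_\nu$. So the projections drop out. Define
\[
N_l=\|u\|_{n-l;\cU_l}+\|u_s\|_{n-l;\cY_l},\qquad\text{so that}\qquad|\hat u|_n\le C\sum_{l=0}^3N_l .
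\]
Estimates \eqref{coer}--\eqref{prod} give $N_0\le C(|\bF|_m+\ve|\hat u|_n)$.

For $l=1,2,3$, write the equation as
\[
L_0u=\Pi_\nu\cD(\bF-H\hat u)-(L-L_0)u .
\]
At each $s$, the definitions of the spaces give
\[
\|\cD\bF\|_{\cZ_l}\le C\big(\|\bF\|_{\cY_l}+\|\bF_s\|_{\cY_{l-1}}\big),\qquad
\|(L-L_0)u\|_{\cZ_l}\le C\big(\|u_s\|_{\cY_l}+\|u_{ss}\|_{\cY_{l-1}}\big).
\]
By Lemma \ref{lem-ell} and the inclusion $\cU_{l-1}\subset\cY_l$, it follows that $N_l\le C(N_{l-1}+|\bF|_n+\ve|\hat u|_n)$. Summing and taking $\ve$ small, we obtain \eqref{lin-est}.

\smallskip
5. \emph{Invertibility.} By \eqref{repr}, \eqref{coer}, and \eqref{src}, we have $\|u\|_{0;L^2}\le C\|Lu\|_{1;\cZ}$ for all $u\in C_c^\infty(\R;\cW)$. Suppose that $L_zf=0$ with $\operatorname{Re}z=\sigma$. Apply this estimate to $\theta(s/R)\operatorname{Re}(e^{zs}f)$ and $\theta(s/R)\operatorname{Im}(e^{zs}f)$, where $\theta$ is a cutoff function. The right side is $O(R^{-1/2})$, so $f=0$.

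By Lemma \ref{lem-ell}, $L_z$ is therefore invertible on the line $\operatorname{Re}z=\sigma$. Its inverse is bounded for $|\operatorname{Im}z|\le\nu$. Plancherel's theorem gives the isomorphism for $H=0$. On the range of $\Pi_\nu$, norms with different numbers of $s$-derivatives are equivalent. Also $\|u\|_{n-3;\cW}\le C|\hat u|_n$, by Hardy's inequality. So \eqref{lin-est} and the method of continuity, applied to $\theta H$ for $0\le\theta\le1$, give the general case. \qed

\section{The Nonlinear Problem: Proofs of Theorems \ref{thm1} and \ref{thm2}}

We first show that an approximate solution can be corrected to an exact one. Let $\sigma$ and $m$ be as in Theorem \ref{thm-lin}. Let $I$ be a half-line on which $e^{\sigma s}$ is bounded and $|\lambda|\le C|\mu|$. Let $\chi(s)$ be smooth, supported in $I$, and equal to $1$ outside a bounded part of $I$. Given $v_a$ on $I$, put
\[
\bN(s,U)=\chi(s)\big(\bF(\lambda,\hat v_a+U)-\bF(\lambda,\hat v_a)-\bF_U(0,0)U\big).
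\]
On any open interval where $\chi=1$,
\begin{equation}\label{split}
\cP(v_a+u)=\cP(v_a)+Lu+\cD\bN(s,\hat u).
\end{equation}

\begin{prop}\label{prop-nl}
There are $\ve,C>0$ such that, if
\[
|\mu|+\|v_a\|_{W^{m+2,\infty}(I;\cW)}+\|f\|_{m+1;\cZ}\le\ve,
\]
then the equation $Lu+\cD\bN(s,\hat u)=f$ has a solution on $Q$ with
\begin{equation}\label{nl-est}
\|u\|_{m-3;\cW}+|\hat u|_m\le C\|f\|_{m+1;\cZ}.
\end{equation}
\end{prop}

\begin{proof}
1. Let $|\hat u|_m\le\delta_0$, with $\delta_0$ small. Since $e^{\sigma s}$ is bounded on $I$, the derivatives $\p_s^j\hat u$ with $j\le m-4$ are $O(\delta_0)$ in $L^\infty(I;\cY_3)$. In the chain rule for up to $m$ derivatives in $s$, at most one factor $\p_s^j\hat u$ has $j>m-4$. Lemma \ref{lem-P}(i) therefore gives
\begin{gather*}
\|\bN_U(s,0)\|_{W^{m+1,\infty}(\R;\cM)}\le C\ve,\qquad |\bN_U(s,\hat u)-\bN_U(s,0)|^0_m\le C\delta_0,\\
|\bN(s,\hat u)|_m+|\bN_s(s,\hat u)|_m\le C(\ve+\delta_0)|\hat u|_m .
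\end{gather*}
Here $\bN_s$ is the derivative at fixed $U$, and we have used $\bN(s,0)=0$. By Lemma \ref{lem-P}(iv), $\bN_U(s,\hat u)$ is $C(\ve+\delta_0)$-admissible; note that $\chi(s)=\chi(\tau)+O(r)$. We fix $\delta_0$ so small that Theorem \ref{thm-lin} applies to such matrices and to their averages.

2. Consider the $C^1$ map
\[
\mathcal T(u)=Lu+\Pi_\nu\cD\bN(s,\hat u)
\]
from the ball $\{|\hat u|_m<\delta_0\}$ of $\Pi_\nu H^0_\sigma(\cW)$ to $\Pi_\nu H_\sigma^0(\cZ)$. By Theorem \ref{thm-lin}(ii), $\mathcal T'(u)$ is invertible. For fixed $\nu$, its inverse is bounded uniformly on the ball.

Suppose that $\mathcal T(u)=\theta\Pi_\nu f$ with $0\le\theta\le1$. Apply \eqref{lin-est} to $u$, with $H=\int_0^1\bN_U(s,\theta'\hat u)\,d\theta'$. Apply it also to $u_s$, with $H=\bN_U(s,\hat u)$ and the source $\theta f_s-\cD\bN_s(s,\hat u)$. This gives
\[
|\hat u|_m\le C\big(|\hat u|_{m-1}+|\hat u_s|_{m-1}\big)\le C\|f\|_{m+1;\cZ}+C(\ve+\delta_0)|\hat u|_m .
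\]
Decreasing $\delta_0$ and then $\ve$, we obtain $|\hat u|_m\le C\|f\|_{m+1;\cZ}\le\delta_0/2$, uniformly in $\nu$.

By the inverse function theorem, the solution $u=0$ at $\theta=0$ continues to a curve $u(\theta)$. This curve is Lipschitz and stays in the ball of radius $\delta_0/2$. It therefore reaches $\theta=1$. Call the endpoint $u_\nu$.

3. Along a sequence $\nu\to\infty$, $u_\nu$ converges weakly to some $u$ satisfying \eqref{nl-est}. By Rellich's theorem, $\hat u_\nu\to\hat u$ locally uniformly in $Q$. Hence the bounded sequence $\bN(s,\hat u_\nu)$ converges weakly to $\bN(s,\hat u)$ in $H^1_\sigma(\cY_3)$. Since $\Pi_\nu$ tends strongly to the identity, $u$ solves the equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We are in case (I), so $\p_s=\lambda\p_\lambda$. Let $\sigma_0$ correspond to $s_*=1$, and fix an integer $N_0>\max\{\sigma_0,2\}$. Given $N\ge N_0$, take $\sigma=N+\frac12$ and $m=N+8$.

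1. We look for $v_a=\sum_{j=1}^N\lambda^jv_j$ with $v_j\in\cW$. By Lemma \ref{lem-P}(ii)--(iii), the coefficient of $\lambda^j$ in the Taylor expansion of $\cP(v_a)$ is $L_jv_j+f_j$. Here $f_j\in\cZ$ depends only on $v_1,\dots,v_{j-1}$. By Lemma \ref{lem-ell}, there is exactly one choice of the $v_j$ for which these coefficients vanish. For this choice, $\cP(v_a)$ and each of its $s$-derivatives are $O(\lambda^{N+1})$ in $\cZ$.

2. Let $I=(-\infty,1]$, let $\chi=1$ for $s\le0$, and put $f=-\chi\cP(v_a)$. Since $N+1>\sigma$, we have $\|f\|_{m+1;\cZ}\le C\mu^{N+1}$. For small $\mu>0$, Proposition \ref{prop-nl} gives $u$. By \eqref{split}, $v=v_a+u$ satisfies $\cP(v)=0$ for $s<0$.

By \eqref{nl-est}, $\|\p_s^ju\|_\cW=O(e^{\sigma s})$ for $j\le N$. Since $\sigma>N$, the profile $v$ is a $C^N$ function of $e^s\ge0$ that vanishes at $0$. Estimate \eqref{est1} now follows from \eqref{prof}. Undoing the rescaling, we obtain a solution of Problem \ref{prob} for $0<t\le t_0=\mu/2$.

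The curve $\Gamma(t)/t$ is $C^1$-close to $\Gamma$. So $\Gamma(t)$ meets the incident shock only at $R^\pm(t)$. Extend $\Phi$ by states (0) and (1). The result is Lipschitz, takes the initial data, and satisfies the slip, jump, and entropy conditions. It is the required solution.

3. Let $v$ and $v'$ be two profiles as in the theorem. These functions and their first two $s$-derivatives have Taylor expansions in $e^s$ with remainders $o(e^{Ns})$. By Step 1, the coefficients agree. Hence $u=v-v'$ is of class $H^2_{\sigma_0}(\cW)$ near $s=-\infty$. It satisfies $Lu+\cD(H\hat u)=0$ with
\begin{equation}\label{Hdiff}
H=\int_0^1\big(\bF_U(\lambda,\hat v'+\theta\hat u)-\bF_U(0,0)\big)\,d\theta .
\end{equation}
By Lemma \ref{lem-P}(iv), $H$ is $\ve$-admissible for $s$ sufficiently negative. Theorem \ref{thm-lin}(i) gives $u=0$ for all sufficiently negative $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
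We are in case (II).

1. By Lemma \ref{lem-ell}, $L_0:\cW\to\cZ$ is invertible. The implicit function theorem gives a solution $v_\mu=O(\mu)$ of $\mathbb P(\mu,v_\mu,0,0)=0$. Since $\Xi$ and $\Psi'$ do not depend on $s$, the corresponding potential is self-similar. This proves (i).

2. Take $\sigma=-\frac12$, $m=8$, and $I=[-1,\infty)$, with $\chi=1$ for $s\ge0$. Extend $v^0-v_\mu$ to $[-1,s_1]$ with $C^{11}$ norm at most $C\delta$. Let $\theta(s)$ be a cutoff equal to $1$ for $s\le s_1/2$ and to $0$ for $s\ge3s_1/4$. Put
\[
v_a=v_\mu+\theta\,(v^0-v_\mu),\qquad f=-\cP(v_a)\ \text{ for } s>0,\qquad f=0\ \text{ for }s\le0 .
\]
Both $v^0$ and $v_\mu$ are solutions. So $f$ is supported in $[s_1/2,s_1]$, and $\|f\|_{9;\cZ}\le C\delta$. Proposition \ref{prop-nl} gives $u$ with $\|u\|_{5;\cW}\le C\delta$. By \eqref{split}, $v=v_a+u$ is the profile of a solution for $s>0$. The Sobolev inequality in $s$ gives \eqref{est2}.

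3. For $s<s_1/2$, we have $Lu+\cD(H\hat u)=0$ with $H=\int_0^1\bN_U(s,\theta'\hat u)\,d\theta'$. This matrix is $C\ve$-admissible. By Theorem \ref{thm-lin}(i) with $\sigma=-\frac12$, $u$ vanishes for $s$ sufficiently negative. Consequently, $u$ is of class $H^2_{\sigma}(\cW)$ on $(-\infty,s_1/2)$ for every $\sigma$. Apply Theorem \ref{thm-lin}(i) again, now with $s_*=s_1/4$ and $\sigma=\sigma_0$. We find $u=0$ for $s\le s_1/4$. Thus $v=v^0$ on $[0,s_1/4]$.

4. Let $v'$ be another solution with the same properties. Extend $v-v'$ by zero to $s<0$. It solves the homogeneous linear equation with the matrix \eqref{Hdiff}, cut off in $0<s<s_1/4$. By \eqref{est2}, this matrix is $C\ve$-admissible. Theorem \ref{thm-lin}(i), with $\sigma=\sigma_0$ and $s_2$ arbitrary, gives $v'=v$.
\end{proof}

\end{document}
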